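\documentclass[12pt]{iopart}
\usepackage{iopams}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\En}{{\cal E}}
\newcommand{\ve}{\varepsilon}
\begin{document}
\title[Beyond quasi-long-range ordering in the $2D$ Heisenberg model]{
Beyond quasi-long-range ordering: the low-temperature correlation function
of the $2D$ Heisenberg and $O(n)$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the classical $O(n)$ model, $n\ge3$, on a square lattice whose size is
sent to infinity before the inverse temperature $\beta$. We prove that the
spin-spin correlation function approaches
$[1-(n-2)\ln R/(2\pi\beta)]_+^{(n-1)/(n-2)}$ {\em uniformly in the distance}
$R$. For the Heisenberg model this is $[1-\eta^{XY}\ln R]_+^2$, where
$\eta^{XY}=1/(2\pi\beta)$. The spin-wave power law $R^{-2\eta^{XY}}$ thus holds
only to first order in $\eta^{XY}\ln R$. We also find the limiting joint
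distribution of two spins and the magnetisation of a finite region, and show
that the correlation length is at least $\exp[(2\pi/(n-2)-o(1))\beta]$ for
every $n\ge3$.
\end{abstract}

\maketitle

The nature of low-temperature order in two-dimensional magnets of continuous
symmetry has been debated for sixty years. The theorem of Mermin and
Wagner~\cite{MW} forbids a spontaneous magnetisation, but leaves open how fast
the correlations decay. In the $XY$ model they decay as a power of the
distance~\cite{Wegner,FS}, which is called quasi-long-range ordering (QLRO).
For spins with $n\ge3$ components, Polyakov~\cite{Polyakov} argued that the
interaction of spin waves makes the effective temperature grow with the length
scale until all order is lost. This picture was contested~\cite{PS}, and
exponential decay at every temperature has been proven only
recently~\cite{OAIdecay,DHY,Li}.

Exponential decay describes the largest distances. At low temperature the
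correlation length is enormous, and one also wants to know the order inside a
{\em finite region}. Kapikranian, Berche and Holovatch~\cite{KBH} treated a
finite Heisenberg lattice ($n=3$) in the spin-wave approximation (SWA). They
found QLRO with twice the exponent of the $XY$ model and supported this by
simulations. Their calculation assumes that all spins stay near one direction,
and it comes with no error estimate. Our aim is to replace it by a proven law
valid at all distances.

We put unit vectors $S_{\bf r}\in\mathbb{R}^n$, $n\ge3$, on the sites
${\bf r}=(x,t)$ of an $L\times L$ torus with $L$ even, and set the coupling and
the lattice spacing to one. The Boltzmann weight is $\rme^{-\beta H}$, with
\begin{equation}
H=-\sum_{\av{{\bf r},{\bf r}'}}S_{\bf r}\cdot S_{{\bf r}'}
\end{equation}
and each nearest-neighbour bond counted once. For each $\beta$, let $\nu$ be
any limit point of these measures as $L\to\infty$. Angular brackets denote
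averages in $\nu$. We write
\begin{equation}\label{profile}
\fl G_2({\bf R})=\av{S_{\bf 0}\cdot S_{\bf R}},\qquad
s=\frac{\ln R}{2\pi\beta},\qquad
\rho_l(s)=[1-(n-2)s]_+^{\,l(l+n-2)/(n-2)},
\end{equation}
where $R=|{\bf R}|$ and $[a]_+=\max(a,0)$. The QLRO law of Ref.~\cite{KBH}
reads $G_2\approx\rme^{-2s}$. The perturbative renormalization
group~\cite{Polyakov,BZ} predicts $G_2\approx\rho_1(s)$ instead, and
$\rho_l(s)$ for the spherical harmonics of degree $l$~\cite{BZG}. We shall
prove these predictions. The precise statements are
(\ref{main})--(\ref{length}) below.

Let us recall what is known rigorously. The infrared bound~\cite{FSS} and the
McBryan--Spencer bound~\cite{MS} confine $G_2$ asymptotically between $1-ns$
and $\rme^{-s}$. At fixed distance the SWA becomes exact as
$\beta\to\infty$~\cite{AGS}. The strongest results come from recent
constructive renormalization group analyses. They give the mass gap, of order
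$\sqrt\beta\,\rme^{-\pi\beta}$, for $n=4$~\cite{OAI4}, and a massive continuum
limit on the scale $\rme^{(2\pi+o(1))\beta}$ for $n=3$~\cite{OAI3}. The scale
at which $\rho_l$ vanishes is therefore already identified in these two cases.
The main theorems of those works do not give the profiles (\ref{profile}),
although it may be possible to extract $\rho_1$ for $n=3,4$ from their
expansions. For $n\ge5$ we know of no earlier proof of the profile or of the
lower bound (\ref{length}). We use no result of Refs.~\cite{OAI4,OAI3}.

The proof bounds the effective temperature from both sides. We first establish
three consequences of reflection positivity. They yield an infrared bound for
{\em nonlinear} block spins, which shows that the effective temperature grows
no faster than predicted. We then show that the stiffness decreases at least
as fast as predicted. A Ward identity links the two estimates and forces both
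to be sharp.

We begin with {\em reflection positivity in diagonal mirrors}. A state is
reflection positive for a reflection $\Theta$ if it is $\Theta$-invariant and
$\av{\bar A\,\Theta A}\ge0$ whenever $A$ depends only on the spins of a closed
half-plane bounded by the mirror. The state $\nu$ inherits this property from
the torus for mirrors parallel to the axes, through sites or through bond
midpoints~\cite{FILS}. For diagonal lines of sites an argument is needed. A
closely related one appears, in three dimensions, in Ref.~\cite{Rot3}.

Let $\nu_1$ be any periodic Gibbs state. Take two parallel lines of sites,
axial or diagonal, which differ by a period of $\nu_1$ perpendicular to them.
Cut from the closed strip between them a slab whose length is a large period.
Repeated reflections of the slab in its two faces fill a ribbon. Give each slab
the reflected marginal of $\nu_1$, and make the two sides of each face
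independent given the spins on it. Fill the plane with independent ribbons and
average over the periods of $\nu_1$ along the lines. The resulting measure is
reflection positive in both lines.

Its entropy per site, relative to the uniform measure, is at least that of
$\nu_1$. Indeed, each slab of the ribbon adds its conditional entropy given one
face. In a tall stack of translated slabs under $\nu_1$, each slab adds at most
this amount, and by subadditivity the entropy per site of the stack is at least
that of $\nu_1$. Now let the length of the slab grow. A limit point $\nu_2$ is
periodic, agrees with $\nu_1$ on the strip, and has the same energy per site.
Its entropy is no smaller, by upper semicontinuity. By the variational
principle (\cite{Georgii}, chapter 15), $\nu_2$ is a Gibbs state.

Next, a Gibbs state is determined by its marginal on two or more adjacent rows.
To see this, apply fixed rotations $O_{\bf r}$ to finitely many spins of the
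lowest known row. By the Gibbs property, this change of variables amounts to
inserting $\rme^{-\beta\Delta H}$. The only factor of it that contains unknown
spins is
$\prod_{\bf r}\exp[\beta(O_{\bf r}S_{\bf r}-S_{\bf r})\cdot S_{{\bf r}-(0,1)}]$.
The conditional average of this factor given the known rows is therefore
determined, for a countable dense set of rotations and by continuity for all.
The functions $S\mapsto\rme^{\beta\sigma\cdot S}$, $|\sigma|=1$, span a dense
set of continuous functions on the sphere. Hence the conditional law of the
next row is determined, and we can continue in both directions.

For axial lines we conclude that $\nu_2=\nu_1$. Every periodic Gibbs state is
thus symmetric about each row and column, and so is invariant under
$2\mathbb{Z}^2$. For diagonal lines and $\nu_1=\nu$, the state $\nu_2$ is then
$2\mathbb{Z}^2$-invariant. It agrees with $\nu$ on every set that can be
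translated into the strip by $2\mathbb{Z}^2$. As the strip is arbitrarily wide,
$\nu$ is reflection positive in all diagonal lines of sites.

Our second tool is a {\em bound on the spectrum of the transfer matrix}. Let
$A$ be a bounded complex function of finitely many spins of the row $t=0$, and
let $A_{\bf r}$ be its translates. Axial reflection positivity gives a positive
measure $\mu_A$ on $|k|\le\pi$, $0\le\lambda\le1$ such that
\begin{equation}\label{spectral}
\av{\bar A\,A_{(x,t)}}=\int\rme^{\rmi kx}\lambda^t\,\rmd\mu_A,\qquad t\ge0.
\end{equation}
We claim that no excitation lies below a free spin wave:
\begin{equation}\label{cone}
1-\lambda\ge2\sqrt\lambda\,|\sin(k/2)|\qquad\mu_A\mbox{-almost everywhere}.
\end{equation}
The argument combines axial and diagonal transfer operators, a device also used
in work on rotational invariance~\cite{Qiu}.

Put $w=\lambda\rme^{\rmi k}$ and let the integer $r$ exceed the diameter of the
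support of $A$. For $|\alpha|,|\gamma|<1$ define
\begin{equation}\label{generating}
\fl {\cal K}(\alpha,\gamma)=\sum_{p,q\ge0}\alpha^p\gamma^q
\av{\bar A\,A_{(p-q,\,p+q+2r)}}
=\int\frac{|w|^{2r}\,\rmd\mu_A}{(1-\alpha w)(1-\gamma\bar w)}.
\end{equation}
Translation by $(1,1)$ is the product of reflections in two neighbouring
diagonals, so it is a positive contraction in the Hilbert space of a diagonal
mirror. For each $q$, the coefficients in (\ref{generating}) are therefore the
moments in $p$ of a complex measure on $[0,1]$ of total variation at most
$\sup|A|^2$. Thus ${\cal K}$ continues analytically to
$\alpha\notin[1,\infty)$, $|\gamma|<1$. The other diagonal gives the same with
$\alpha$ and $\gamma$ exchanged.

Use the coordinate $\zeta=\ln\tan(a/4)$, where $\alpha=\rme^{\rmi a}$ and
$0<{\rm Re}\,a<2\pi$. It maps $\mathbb{C}\setminus[0,\infty)$ onto
$|{\rm Im}\,\zeta|<\pi/2$, and the slit unit disc onto
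$0<{\rm Im}\,\zeta<\pi/2$. Treating $\gamma$ alike, we find ${\cal K}$ analytic
in the tube over the union of $(-\pi/2,\pi/2)\times(0,\pi/2)$ and its
transpose. By Bochner's theorem (\cite{Hormander}, theorem 2.5.10), a function
analytic in a connected tube extends to its convex hull. The base of this hull
contains $(-\pi/4,\pi/2)^2$. Hence ${\cal K}$ is analytic in
$\Omega\times\Omega$, where
\[
\Omega=\{\rme^{E+\rmi k}:\ 0<k<2\pi,\ \sinh(E/2)<\sin(k/2)\}.
\]
Suppose that $\Omega$ meets the set ${\cal Z}$ of points $1/w$ with $w\ne0$ in
the support of $\mu_A$. The component of $\Omega\setminus{\cal Z}$ containing
the slit disc then has a point $\alpha_0$ closer to ${\cal Z}$ than to
$\partial\Omega$. The integral formula (\ref{generating}) holds near
$(\alpha_0,\bar\alpha_0)$. Its Taylor coefficient of order $(m,m)$ there is
$\int|w|^{2r+2m}|1-\alpha_0w|^{-2m-2}\rmd\mu_A$, whose $2m$th root tends to
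$1/{\rm dist}(\alpha_0,{\cal Z})$. This contradicts Cauchy's estimate and
proves (\ref{cone}). We shall use two of its consequences:
\begin{equation}\label{cone2}
\fl |k|\le C(1-\lambda),\qquad
1-\lambda\ge k_0(1-2k_0)\quad\mbox{if }|k|\ge k_0,\ 0\le k_0\le1.
\end{equation}

The third tool is a {\em bound on the energy of a nonlinear observable},
\[
\En(A)=\frac12\av{|A_{(0,1)}-A|^2}=\int(1-\lambda)\,\rmd\mu_A.
\]
Let $A$ be a real polynomial in the Cartesian components of finitely many spins
of the row. Denote these spins collectively by $S$, and those just above them
by $S'$. On the torus their joint density is $\rme^{\beta S\cdot S'}W(S,S')$.
The kernel $W$ is positive semidefinite, since the model with the bonds between
$S$ and $S'$ removed is still reflection positive.

Take Bose operators with $[a_i,a_j^\dagger]=\delta_{ij}/\beta$, and coherent
states with $a_i|S)=S_i|S)$ and $(S|S')=\rme^{\beta S\cdot S'}$. For
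${\cal B}=A(a)-A(a^\dagger)$, normal ordering gives
\[
\fl (S|{\cal B}^\dagger{\cal B}|S')=\rme^{\beta S\cdot S'}\Big[
\sum_{\alpha\ne0}\frac{\partial^\alpha A(S)\,\partial^\alpha A(S')}
{\beta^{|\alpha|}\,\alpha!}-(A(S)-A(S'))^2\Big],
\]
where $\alpha$ runs over multi-indices. This kernel is positive semidefinite,
so its integral against $W$ is non-negative. The Schwarz inequality and the
limit $L\to\infty$ now give
\begin{equation}\label{energy}
\fl 2\En(A)\le\sum_{\alpha\ne0}
\frac{\av{|\partial^\alpha A|^2}}{\beta^{|\alpha|}\,\alpha!}
=\av{{\rm E}_Z|A(S+Z)-A(S)|^2}.
\end{equation}
Here $Z$ has independent circular complex Gaussian components with
${\rm E}_Z|Z_i|^2=1/\beta$. The bound extends to complex polynomials by adding
real and imaginary parts.

We can now turn to the {\em block spins}. Fix $0<s_*<1/(n-2)$ and a small
$\ve>0$. Let $M$ be an even integer nearest to $\rme^{2\pi\beta\ve}$, and put
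$\ell_j=M^j$ for $0\le j\le j_*=\lfloor s_*/\ve\rfloor$. The number of steps
does not depend on $\beta$. Below, $o(1)$ refers to $\beta\to\infty$ at fixed
$\ve$. Constants $C$, and those in $O(\cdot)$, are independent of $\beta$,
$\ve$ and $j$. Constants $C'$ may depend on $\ve$ and on auxiliary functions,
but not on $\beta$.

Choose a smooth $O(n)$-covariant map $\Phi$ of $\mathbb{R}^n$ with $|\Phi|\le1$
and $\Phi(v)=v/|v|$ for $|v|\ge1/2$. The block spin $F_j$ is a function of
$\ell_j$ consecutive spins of a row, starting from $F_0=\Phi(S_{\bf 0})$. At
step $j<j_*$ write $\ell=\ell_j$, let $\tau$ be the translation by $(\ell,0)$,
and put $F^{(i)}=\tau^iF_j$. With sums over $0\le i<M$, define
\begin{equation}
\fl v=\frac1M\sum_iF^{(i)},\qquad
\Sigma=\frac1M\sum_i(F^{(i)}-v)(F^{(i)}-v)^{\top},\qquad F_{j+1}=\Phi(v).
\end{equation}
The sensitivity of $F_j$ to the original spins is measured by the $n\times n$
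matrix $\Gamma_j=\ell_j\nabla F_j\nabla F_j^{\top}$, where $\nabla$ is the
gradient in all Cartesian spin components. By the chain rule,
\begin{equation}\label{chain}
\Gamma_{j+1}=\Phi'(v)\,\bar\Gamma\,\Phi'(v)^{\top},\qquad
\bar\Gamma=\frac1M\sum_i\tau^i\Gamma_j.
\end{equation}
In particular $|\Gamma_j|\le C'$. Our infrared bound states that
\begin{equation}\label{IR}
\av{\chi\cdot\Sigma\chi}\le\ve\av{\chi\cdot\bar\Gamma\chi}+o(1)
\end{equation}
for every continuous vector function $\chi$ of $(v,\Sigma)$. We prove along
with it that
\begin{equation}\label{rows}
\av{|v_{(0,t)}-v|^2}=o(1)\qquad\mbox{uniformly for }0\le t\le M\ell.
\end{equation}

It suffices to treat polynomial $\Phi$ and $\chi$. Indeed, the recursion
consists of averages and at most $j_*+1$ applications of $\Phi$. A $C^1$
approximation of $\Phi$ on the ball $|v|\le2$ therefore changes $v$, $\Sigma$
and $\bar\Gamma$ by an amount which is small uniformly in $\beta$ and in the
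configuration.

Write $A(S+Z)=A(S)+\nabla A\cdot Z+{\cal R}$, and note that
${\rm E}_Z{\cal R}=0$. Say that $A$ has scale $\ell$ if, uniformly in $S$,
\[
|A|\le C',\qquad|\nabla A|\le C'\ell^{-1/2},\qquad
({\rm E}_Z|{\cal R}|^p)^{1/p}\le C'_p\,\beta^{-1}\ell^{-1/2}
\]
for all finite $p$. A single spin has scale 1. By Taylor's formula, a fixed
polynomial in quantities of scale $\ell$ has scale $\ell$. An average with
bounded weights of $M$ such quantities with disjoint supports has scale
$M\ell$, by the Marcinkiewicz--Zygmund inequality for the independent centred
remainders. Hence $F_j$ has scale $\ell$, while $v$, $\Sigma$, $\chi$ and the
Fourier modes
\[
\hat F_m=\frac1M\sum_i\rme^{-\rmi k_mi}F^{(i)},\qquad
k_m=\frac{2\pi m}M,\qquad-\frac M2<m\le\frac M2,
\]
have scale $M\ell$. For any $A$ of scale $M\ell$, (\ref{energy}) gives
\begin{equation}\label{energy2}
\En(A)\le\frac{\av{|\nabla A|^2}}{2\beta}+\frac{C'}{\beta^2M\ell}
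\le\frac{C'}{\beta M\ell}.
\end{equation}
Since $1-\lambda^t\le t(1-\lambda)$, this proves (\ref{rows}).

For $m\ne0$, summation by parts gives $\hat F_m=(\tau-1)A$, where $mA/M$ has
scale $M\ell$. By (\ref{cone2}), $|\rme^{\rmi k\ell}-1|\le C\ell(1-\lambda)$.
The Schwarz inequality in (\ref{spectral}) then gives the rough estimate
\begin{equation}\label{rough}
\av{|\hat F_m|^2}\le C\ell\,[\En(\hat F_m)\En(A)]^{1/2}\le C'/(\beta|m|).
\end{equation}
In Parseval's identity
$\chi\cdot\Sigma\chi=\sum_{m\ne0}|\chi\cdot\hat F_m|^2$ we may therefore keep
only the modes $\beta\le|m|\le M/\beta$, at a cost of $C'\ln\beta/\beta$.

For such a mode take $A=\chi\cdot\hat F_m$. By (\ref{rough}) the term
containing $\nabla\chi$ is negligible in (\ref{energy2}), so that
$\En(A)\le[\av{\chi\cdot\bar\Gamma\chi}+o(1)]/(2\beta M\ell)$. Also
$|\tau A-\rme^{\rmi k_m}A|\le C'/M$, because $\tau$ replaces just one of the
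$M$ blocks. Hence the set where
$|\rme^{\rmi k\ell}-\rme^{\rmi k_m}|>\beta^{-1/4}|k_m|$ has $\mu_A$-measure at
most $C'\beta^{1/2}/m^2$. Outside this set $|k|\ge(1-o(1))|k_m|/\ell$, and by
(\ref{cone2}) the same lower bound holds for $1-\lambda$. Thus, uniformly in
$m$,
\[
\av{|\chi\cdot\hat F_m|^2}\le
\frac{\av{\chi\cdot\bar\Gamma\chi}+o(1)}{4\pi\beta|m|}
+\frac{C'\beta^{1/2}}{m^2}.
\]
Summing over both signs of $m$ proves (\ref{IR}).

Iteration of (\ref{IR}) gives the {\em upper bound on the effective
temperature}. Define
\[
g_0=1,\qquad g_{j+1}=g_j+(n-2)\ve g_j^2+C_n\ve^2g_j^3,
\]
with a large constant $C_n$ depending only on $n$. For small $\ve$ we have
$n\ve g_j\le1/2$ at all steps, and
\begin{equation}\label{flow}
\fl\frac1{g_{j+1}}=\frac1{g_j}-(n-2)\ve+O(\ve^2),\qquad
\frac1{g_j}=1-(n-2)j\ve+O(\ve).
\end{equation}
For bounded random symmetric matrices, write $A\lesssim A'$ if the positive
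part of $A-A'$ tends to zero in mean. We show by induction that $|F_j|=1$ with
probability $1-o(1)$ and that $\Gamma_j\lesssim g_j(1-F_jF_j^{\top})$. This is
clear for $j=0$.

Assume it at step $j$, and write $g=g_j$ and $N=F_{j+1}$. Averaging over the
blocks gives $\bar\Gamma\lesssim g(1-vv^{\top}-\Sigma)\le g$. Take for $\chi$
in (\ref{IR}) the columns of $[\Sigma-\ve g]_+^{1/2}$ and sum over them. This
shows that $\av{\tr[\Sigma-\ve g]_+^2}=o(1)$. Since $|v|^2=1-\tr\Sigma+o(1)$ in
probability, we have $|v|>1/2$ with probability $1-o(1)$, and
$N\cdot\bar\Gamma N\lesssim n\ve g^2$. Now use (\ref{IR}) again, with
$\chi=[N\cdot\Sigma N-n\ve^2g^2]_+^{1/2}N$. Together the two applications give
\begin{equation}\label{upper}
\Sigma\lesssim\ve g_j,\qquad N\cdot\Sigma N\lesssim n\ve^2g_j^2.
\end{equation}
For $|v|>1/2$ we have $\Phi'(v)=P/|v|$, where $P=1-NN^{\top}$. Thus
$\Gamma_{j+1}N=0$. Uniformly in unit vectors $e\perp N$, (\ref{chain}) and
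(\ref{upper}) give
\[
\fl e\cdot\Gamma_{j+1}e\lesssim g\,\frac{1-e\cdot\Sigma e}{1-\tr\Sigma}
\lesssim g\,\frac{1-e\cdot\Sigma e}{1-e\cdot\Sigma e-(n-2)\ve g-n\ve^2g^2}
\lesssim g_{j+1},
\]
where the quotients are taken on an event of probability $1-o(1)$ on which the
denominators exceed $1/4$. This completes the induction. The factor $n-2$
counts the directions perpendicular to both $N$ and $e$.

For the opposite bound we study the {\em stiffness of a square with pinned
boundary}. This quantity, and the idea that non-commuting rotations reduce it
from one scale to the next, appear in Refs.~\cite{OAI4,OAI3}. The rate obtained
there by this method is sharp for $n=4$ and is half the true one for $n=3$. The
bound (\ref{upper}) will let us reach the sharp rate for all $n$.

Let $T_a$ be the generators of rotations in the coordinate planes, taken as an
orthonormal basis of ${\rm so}(n)$. Then $\sum_a|T_av|^2=(n-1)|v|^2$. The
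structure constants $\varkappa_{iab}=(T_i,[T_a,T_b])$ obey
$\sum_{i,b}\varkappa_{iab}\varkappa_{ia'b}=2(n-2)\delta_{aa'}$. For an
${\rm so}(n)$-valued function $f$ of the sites, let $X_f$ be the derivative
along the rotation $\delta S_{\bf r}=f_{\bf r}S_{\bf r}$. These derivatives
preserve the uniform measure and satisfy $[X_f,X_{f'}]=X_{[f',f]}$.

At step $j$, divide the plane into square cells $c$ of side $\ell$, with
neighbouring cells sharing their boundary sites. Let $U_c$ be the part of
$\beta H$ in $c$, with boundary bonds given weight $1/2$. Put
$h_c=-\ln\int\rme^{-U_c}$, the integral being over the interior spins. Constant
rotations annihilate $h_c$. With $\|f\|=\max_c|f|+\ell\max_c|\nabla f|$, where
$\nabla$ is now the lattice gradient, we have in every $L^p(\nu)$, $p<\infty$,
\begin{equation}\label{moments}
\fl\Big\|\sum_cX_{f_c}h_c\Big\|_p\le C\Big(\beta\sum_c\|f_c\|^2\Big)^{1/2},
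\qquad
\|X_{f_1}\cdots X_{f_k}h_c\|_p\le C\beta^{k/2}\prod_i\|f_i\|.
\end{equation}

To prove this, replace $S_{\bf r}\cdot S_{{\bf r}'}$ on each bond $b$ of the
torus by $S_{\bf r}\cdot\rme^{\alpha_bT_a}S_{{\bf r}'}$. The partition function
does not increase: its Fourier expansion in the angles of the plane of $T_a$
has non-negative terms, and these only acquire phases. Taylor's formula then
gives
\[
\av{\exp(\beta\sum_b\alpha_b\,S_{\bf r}\cdot T_aS_{{\bf r}'})}
\le\exp(\beta\sum_b\alpha_b^2/2).
\]
The first bound follows, because $X_fh_c$ is the conditional average of the
current $X_fU_c$ given all cell boundaries. Next, $X_f$ acts on
$S_{\bf r}\cdot AS_{{\bf r}'}$ by
$A\mapsto[A,f_{\bf r}]+A(f_{{\bf r}'}-f_{\bf r})$. For $\|f_i\|\le1$, each
derivative of $U_c$ of order two or more is thus a current with coefficients
$O(1/\ell)$ plus a term bounded by $C\beta$. The derivatives of $h_c$ are sums
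of conditional cumulants of those of $U_c$, so H\"older's inequality gives the
second bound.

From now until (\ref{delta}) we measure lengths in units of $\ell$. Let
$y^1,y^2$ be the coordinates relative to the centre of a cell. Its stiffness is
the quadratic form on pairs $A=(A_1,A_2)$ of elements of ${\rm so}(n)$ given by
\begin{equation}
D_c(A,A)=\beta^{-1}X_{y^1A_1+y^2A_2}^2h_c.
\end{equation}
We denote its blocks by $D_c^{\mu\mu'}$, and put $d_c=(D_c^{11}+D_c^{22})/2$
and $K_j=\av{\tr d_c}=\av{\tr D_c^{11}}$. By (\ref{moments}), all moments of
$D_c$ are bounded. Since $X_f^2h_c$ is the conditional average of $X_f^2U_c$
minus a variance, we also have $d_c\le1$ and $K_0\le n-1$.

Let $B=[0,M]^2$ be a cell of the next step. Given the spins on $\partial B$,
those on the boundaries of the small cells have weight $\rme^{-{\cal H}}$, with
${\cal H}=\sum_{c\subset B}h_c$. Therefore
$X_f^2h_B=\av{X_f^2{\cal H}|\partial B}-{\rm Var}(X_f{\cal H}|\partial B)$. On
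a small cell, each normalised coordinate of $B$ is $y^\mu/M$ plus a constant.
The constants produce only commutator terms, to which the first bound in
(\ref{moments}) applies. In $L^2$ we obtain
\[
D_B=M^{-2}\sum_{c\subset B}\av{D_c|\partial B}-V+O(\beta^{-1/2}),
\]
where $V\ge0$ is a conditional covariance with bounded moments. No commutator
appears in the trace, so that exactly
\begin{equation}\label{drop}
\fl K_j-K_{j+1}=\frac12\av{\tr V}
=\frac1{\beta M^2}\sum_i\av{{\rm Var}(I_i|\partial B)},\qquad
I_i=\sum_{c\subset B}X_{y^1T_i}h_c.
\end{equation}

At most steps the stiffness is nearly constant over $B$. Put
$e_j^2=M^{-2}\sum_c\av{|D_c-D_B|^2}$, using the Hilbert--Schmidt norm. Expand
the square and use $\av{|V||D_B|}\le C\av{\tr V}^{1/2}$ to get
\[
e_j^2\le\av{|D_c|^2}-\av{|D_B|^2}+C(K_j-K_{j+1})^{1/2}+o(1).
\]
The first two terms telescope and the $K_j$ are bounded, so
$\sum_je_j^2\le C\ve^{-1/2}$ for large $\beta$. By H\"older's inequality,
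\begin{equation}\label{omega}
\omega_j=(e_j+\ve)^{1/2}\quad\mbox{satisfies}\quad\omega_j\le C,\qquad
\ve\sum_{j<j_*}\omega_j\le C\ve^{1/8}.
\end{equation}
The stiffness is also nearly isotropic. Any entry $O_c$ of $D_c^{12}$ is odd
under reflection in a midline of $B$, and any entry $O_c$ of
$D_c^{11}-D_c^{22}$ is odd under reflection in a diagonal. If the mirror does
not cut $c$ and maps it to $c'$, reflection positivity gives
$\av{O_cO_{c'}}\le0$, that is, $2\av{O_c^2}\le\av{(O_c-O_{c'})^2}$. Averaging
over these cells gives $\av{O_c^2}\le Ce_j^2$. Hence
\begin{equation}\label{isotropy}
M^{-2}\sum_{c\subset B}\av{|D_c^{\mu\mu'}-\delta^{\mu\mu'}d_B|^2}\le Ce_j^2.
\end{equation}

We next {\em link the stiffness to the block spins} by a Ward identity, in the
manner of Mermin~\cite{Mermin}. Let $v_B$ be the average $v$ on the bottom side
of $B$, and let $N=\Phi(v_B)$. Let $\chi\in\mathbb{R}^n$ and $T\in{\rm so}(n)$
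be measurable functions of the spins on $\partial B$, bounded by $C$. Choose an
integer height $t_0\in[M/4,3M/4]$, and form $F^{(i)}$, $v$, $\Sigma$ and
$\hat F_m$ on that row of $B$. For $\beta\le m\le M/\beta$ put
\[
\phi(x,t)=\sqrt2\,\sin\frac{\pi mx}M\;
\frac{\sinh(\pi mt/M)}{\sinh(\pi mt_0/M)}\qquad(t\le t_0),
\]
with $t,t_0$ replaced by $M-t,M-t_0$ for $t\ge t_0$. Let $f=\phi T$ and
$\tilde F_m=M^{-1}\sum_i\phi(i,t_0)(F^{(i)}-v_B)$. As $f$ vanishes on
$\partial B$, integration by parts gives
$\av{(X_f{\cal H})^2}=\av{X_f^2{\cal H}}$ and
\begin{equation}\label{ward}
\fl\frac{2\av{\chi\cdot X_f\tilde F_m}}{2\pi\beta m}
=\frac{2\av{\chi\cdot\tilde F_m\,X_f{\cal H}}}{2\pi\beta m}
\le\av{(\chi\cdot\tilde F_m)^2}+\frac{\av{X_f^2{\cal H}}}{(2\pi\beta m)^2}.
\end{equation}

On one block $\phi$ varies by $O(m/M)$. Covariance of the block spins and
$|\Gamma_j|\le C'$ therefore give
$X_f\tilde F_m=T(v-{\rm Re}\,\hat F_m)+o(1)$. Inside a cell at height $t$, the
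$k$th derivatives of $\phi$ are at most $C(m/M)^k\rme^{-\pi m|t-t_0|/M}$. By
(\ref{moments}), we may replace $\phi$ by its linear part in each cell:
\[
\fl\av{X_f^2{\cal H}}=\beta\sum_c\av{D_c(\nabla\phi\,T,\nabla\phi\,T)}
+o(\beta m),\qquad\sum_c|\nabla\phi|^2=2\pi m(1+o(1)).
\]
For each cell, the average of $|\nabla\phi|^2$ over $t_0$ is at most $Cm/M^2$.
By (\ref{isotropy}), the average of $\av{X_f^2{\cal H}}$ over $t_0$ is thus at
most $2\pi\beta m[\av{d_B(T,T)}+Ce_j+o(1)]$.

Now sum (\ref{ward}) over $m$, noting that $\sum_m1/(2\pi\beta m)=\ve+o(1)$.
The terms with $\hat F_m$ contribute $O(1/\beta)$, by Parseval's identity.
Bessel's inequality and (\ref{rows}) bound
$\sum_m\av{(\chi\cdot\tilde F_m)^2}$ by $\av{\chi\cdot\Sigma\chi}+o(1)$. Also
$\av{|v-N|}\le C\ve+o(1)$, by (\ref{rows}) and (\ref{upper}). With the first
term on the right averaged over $t_0$, we arrive at
\begin{equation}\label{link}
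2\av{\chi\cdot TN}\le\ve^{-1}\av{\chi\cdot\Sigma\chi}+\av{d_B(T,T)}
+C\omega_j^2+o(1).
\end{equation}

Define the form $\Pi(T,T)=|TN|^2$ and put
\[
\Delta=d_B-\Pi/g_j,\qquad\delta_j=[K_j-(n-1)/g_j]_+.
\]
Choose $\chi=TN/g_j$ in (\ref{link}) and use (\ref{upper}). This gives
$\av{\Delta(T,T)}\ge-C\omega_j^2-o(1)$. Let $T$ be a unit eigenvector for the
lowest eigenvalue of $\Delta$ when that is negative, and zero otherwise. The
negative part of $\Delta$ then obeys $\av{|\Delta_-|}\le C\omega_j^2+o(1)$.
Its third moment is bounded, so $\av{|\Delta_-|^2}\le C\omega_j+o(1)$.
Moreover, $\Delta\le1$ and
$\av{\tr\Delta}=K_{j+1}-(n-1)/g_j+o(1)\le\delta_j+o(1)$. It follows that
\begin{equation}\label{shape}
\fl\av{|\Delta|+|\Delta|^2}\le C(\delta_j+\omega_j)+o(1),\qquad
K_j\ge(n-1)/g_j-C\omega_j-o(1).
\end{equation}
Use (\ref{link}) a second time, with $\chi$ running over the columns of
$P=1-NN^{\top}$ and $T=g_j(\chi N^{\top}-N\chi^{\top})$. Summing over the
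columns gives
\begin{equation}\label{lower}
\av{\tr\Sigma}\ge\ve[(n-1)g_j-C(\delta_j+\omega_j)]-o(1).
\end{equation}
The bound (\ref{upper}) is therefore saturated if $\delta_j$ is small.

To control $\delta_j$ we need the {\em decrease of the stiffness}, that is, a
lower bound on the variances in (\ref{drop}). We construct a test function for
them. Let $b$ be smooth, equal to 1 on $[0,1/2]$ and to 0 beyond 1. For
$z\in\mathbb{R}^2$ put
\begin{equation}\label{psi}
\fl\psi(z)=\int_4^{M/\beta^2}z_1\,b(|z|/u)\,\frac{\rmd u}u,\qquad
\Lambda=\ln\frac M{4\beta^2}=2\pi\beta\ve(1+o(1)).
\end{equation}
Then $\psi=\Lambda z_1$ for $|z|\le2$, $|\nabla\psi|\le C\Lambda$, and the
derivatives of order $k\ge2$ are at most $C(1+|z|)^{1-k}$. For
$4\le|z|\le M/(2\beta^2)$ we have $\psi=z_1({\rm const}-\ln|z|)$, whose
Laplacian is $-2z_1/|z|^2$. Hence
\begin{equation}\label{psinorm}
\sum_{\mu,\mu'}\int(\partial_\mu\partial_{\mu'}\psi)^2
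=\int(\nabla^2\psi)^2=4\pi\Lambda+O(1).
\end{equation}
Fix a smooth function $0\le\theta\le1$, supported inside the unit square and
equal to 1 outside a set of area $\ve$. The kernel
$q(z,z')=\theta(z/M)\theta(z'/M)\psi(z-z')$ is antisymmetric. For large $\beta$
it obeys the same derivative bounds as $\psi$, since $|z-z'|\le M/\beta^2$ on
its support.

For a vertex $z$ of the cell grid, let $\varphi_z$ be bilinear on each cell,
equal to 1 at $z$ and to 0 at the other vertices. Let the numerals $1,\dots,4$
stand for summed pairs $(z,a)$. Write $X_1=X_{\varphi_zT_a}$,
${\cal H}_{12}=X_1X_2{\cal H}$ and so on. With the symmetric array
$p_{12}=\varkappa_{iab}\,q(z,z')$, where $1=(z,a)$ and $2=(z',b)$, the test
function is
\[
Q_i=p_{12}({\cal H}_1{\cal H}_2-{\cal H}_{12}).
\]
Two integrations by parts give
$\av{Q_iA|\partial B}=p_{12}\av{X_1X_2A|\partial B}$ for any smooth $A$. In
particular $\av{Q_i|\partial B}=0$. Taking $A=Q_i$ and integrating by parts
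once more, we get
\begin{equation}\label{Qsquare}
\av{Q_i^2}=p_{12}p_{34}
\av{2{\cal H}_{31}{\cal H}_{42}+2{\cal H}_{2341}-{\cal H}_{3412}}.
\end{equation}

When both arguments are vertices of one cell, $q$ equals
$\Lambda\theta_c^2(z_1-z_1')$ up to $C'\Lambda/M$, where $\theta_c$ is the
cut-off at the centre of the cell. This error is exponentially small in
$\beta$, and by (\ref{moments}) it is negligible. On functions of that cell,
$p_{12}X_1X_2$ thus acts as
\[
\Lambda\theta_c^2\sum_{a,b}\varkappa_{iab}
(X_{y^1T_a}X_{T_b}-X_{T_a}X_{y^1T_b}).
\]
The second term has zero average, by the $O(n)$ invariance of $\nu$. For the
first, use $X_{T_b}X_{y^1T_i}h_c=X_{y^1[T_i,T_b]}h_c$ and
$\sum_{i,b}\varkappa_{iab}[T_i,T_b]=-2(n-2)T_a$. The result is
\begin{equation}\label{numerator}
\sum_i\av{Q_iI_i}=-2(n-2)\beta\Lambda M^2[K_j+O(\ve)+o(1)].
\end{equation}
The fourth derivatives in (\ref{Qsquare}) also involve one cell at a time. Each
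contains two constant and two linear rotations. Commuting the constant ones to
the right leaves second derivatives of $h_c$, so these terms total
$O(\beta\Lambda^2M^2)$.

In the first term of (\ref{Qsquare}), expand the bilinear interpolation of $q$
on $c\times c'$ in the functions $y^0=1$, $y^1$, $y^2$, $y^3=y^1y^2$ of each
cell. The coefficients $q_{\alpha\alpha'}(c,c')$ are local averages of the
corresponding derivatives of $q$. With all indices summed, the term becomes
\[
\fl2\sum_{c,c'}q_{\alpha\alpha'}q_{\gamma\gamma'}\,
\varkappa_{iab}\varkappa_{ia'b'}
\av{(X_{y^\gamma T_{a'}}X_{y^\alpha T_a}h_c)
(X_{y^{\gamma'}T_{b'}}X_{y^{\alpha'}T_b}h_{c'})}.
\]
Only $\alpha,\alpha'\ne0$ contribute. An index $\gamma=0$ or $\gamma'=0$ turns
the corresponding factor into a first derivative, by commutation. There are
three cases.

(i) Exactly one of $\gamma,\gamma'$ is zero, say $\gamma'$. The coefficient is
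at most $C\Lambda/(1+|c-c'|)$. For fixed $c$, the sum over $c'$ has $L^2$ norm
at most $C\beta^{1/2}\Lambda^{3/2}$, by (\ref{moments}). These terms total
$O(\beta^{3/2}\Lambda^{3/2}M^2)$.

(ii) Both are zero. Insert (\ref{psi}) in the two factors $q$, with scales $u$
and $u'$, and let $r=\min(u,u')$. The coefficient then vanishes for
$|c-c'|>Cr$. It is a smooth function of the cell centres whose derivatives of
order $k\ge0$ are $O(r^{-k})$, since on its support one factor is $O(r)$ and
the other is $O(1/r)$. Split it smoothly into $O(M^2/r^2)$ pieces of diameter
$O(r)$, and expand each in an absolutely convergent Fourier series. Every term
is a product of a function of $c$ and a function of $c'$, each with sum of
squares $O(r^2)$. By (\ref{moments}), a piece contributes $O(\beta r^2)$.
Integration over $u$ and $u'$ gives a total of $O(\beta\Lambda^2M^2)$.

(iii) Neither is zero. Terms with an index 3 have coefficients
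$O((1+|c-c'|)^{-3})$ and total $O(\beta^2M^2)$. In the others, each factor is
an entry of $\beta D$ up to $O(\beta^{1/2})$. The absolute values of the
coefficients sum to $O(\Lambda)$ over either cell. By (\ref{isotropy}), we may
replace $D^{\gamma\alpha}$ by $\delta^{\gamma\alpha}d_B$ in both factors, with
an error of at most $C\beta^2\Lambda M^2(e_j+o(1))$. What remains is
\[
\fl2\beta^2\av{{\cal Q}(d_B)}\sum_{c,c'}\sum_{\mu,\mu'=1}^2q_{\mu\mu'}^2,
\qquad
{\cal Q}(d)=\sum\varkappa_{iab}\varkappa_{ia'b'}d_{aa'}d_{bb'}.
\]
By (\ref{psinorm}), the sum of $q_{\mu\mu'}^2$ is at most
$4\pi\Lambda M^2(1+o(1))$. For $|N|=1$, the form $\Pi$ is the projection on the
$n-1$ generators that move $N$. Any two of these have a commutator of unit
norm, so ${\cal Q}(\Pi)=(n-1)(n-2)$.

We collect the three cases, using (\ref{shape}) and
$(\Lambda/\beta)^{1/2}\le C\omega_j$:
\begin{equation}\label{denominator}
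\fl\sum_i\av{Q_i^2}\le8\pi\beta^2\Lambda M^2
\Big[\frac{(n-1)(n-2)}{g_j^2}+C(\delta_j+\omega_j)+o(1)\Big].
\end{equation}
The Schwarz inequality in (\ref{drop}), with (\ref{numerator}),
(\ref{denominator}) and the lower bound on $K_j$ in (\ref{shape}), now gives
\[
\fl K_j-K_{j+1}\ge\frac{(\sum_i\av{Q_iI_i})^2}{\beta M^2\sum_i\av{Q_i^2}}
\ge\ve[(n-1)(n-2)-C(\delta_j+\omega_j)]-o(1).
\]
By (\ref{flow}), the leading term equals the decrease of $(n-1)/g_j$ up to
$O(\ve^2)$. Hence $\delta_{j+1}\le(1+C\ve)\delta_j+C\ve\omega_j+o(1)$. Since
$\delta_0=0$, (\ref{omega}) yields
\begin{equation}\label{delta}
\delta_j\le C\ve^{1/8}+o(1)\qquad\mbox{for all }j\le j_*.
\end{equation}

It remains to {\em return to the original spins}. Consider one block, with
$N=F_{j+1}$ and $P=1-NN^{\top}$. The bounds (\ref{upper}) and (\ref{lower})
imply
\begin{equation}\label{saturation}
\av{|P\Sigma P-\ve g_jP|}\le C\ve(\delta_j+\omega_j)+o(1).
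\end{equation}
For unit vectors, $|F^{(i)}-N|^2=2(1-N\cdot F^{(i)})$. By (\ref{upper}), this
quantity has mean $O(\ve)$ and variance $O(\ve^2)$ over the block, with
probability $1-o(1)$. Hence
$M^{-1}\sum_i|F^{(i)}-N|^3\lesssim C\ve^{3/2}$.

Let $Y$ be a spherical harmonic of degree $l\ge1$, on which constants may now
depend. Expand $Y(F^{(i)})$ on the sphere around $N$, to second order in
$PF^{(i)}$. The linear term averages to $Pv=0$. By (\ref{saturation}), the
quadratic term gives the spherical Laplacian of $Y$, which is $-l(l+n-2)Y$.
Thus
\[
\frac1M\sum_iY(F^{(i)})=\Big[1-\frac12\,l(l+n-2)\ve g_j\Big]Y(F_{j+1}),
\]
with a mean absolute error of at most $C\ve(\delta_j+\omega_j)+o(1)$. Let
$\bar Y_j$ be the average of $Y(S_{\bf r})$ over the $\ell_j$ sites of the
block $F_j$. Iterating, and using (\ref{flow}), (\ref{omega}) and
(\ref{delta}), we find
\begin{equation}\label{segment}
\av{|\bar Y_j-\rho_l(j\ve)^{1/2}\,Y(F_j)|}\le C\ve^{1/8}+o(1).
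\end{equation}

Let $P_l$ be the Gegenbauer polynomial of the sphere, normalised by $P_l(1)=1$.
Then $P_l(S\cdot S')=\sum_YY(S)Y(S')$ for a suitable real basis of harmonics.
Put $G({\bf R})=\av{P_l(S_{\bf 0}\cdot S_{\bf R})}$. By (\ref{segment}), the
average of $G$ over pairs of sites in a segment of length $\ell_j$ is
$\rho_l(j\ve)+O(\ve^{1/8})+o(1)$. By (\ref{spectral}), $G$ is non-negative and
non-increasing along an axis. That average therefore lies between $G(0,\ell_j)$
and $G(0,\ell_{j-1})+2/M$. Let $\beta\to\infty$, then $\ve\to0$, then
$s_*\to1/(n-2)$. Monotonicity gives $G-\rho_l(s)\to0$ uniformly along the axis.
For $|x|\le t$, (\ref{cone2}) gives $1-\cos kx\le Ct(1-\lambda)$, whence
\[
0\le G(0,t)-G(x,t)\le C[G(0,\lfloor t/2\rfloor)-G(0,t)].
\]
The right-hand side tends to zero uniformly in $t$. We have thus proven our
main result: {\em for every $n\ge3$, every $l\ge1$ and any choice of the limit
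states $\nu$,}
\begin{equation}\label{main}
\fl\lim_{\beta\to\infty}\ \sup_{{\bf R}\ne0}\left|
\av{P_l(S_{\bf 0}\cdot S_{\bf R})}
-\Big[1-\frac{(n-2)\ln R}{2\pi\beta}\Big]_+^{\,l(l+n-2)/(n-2)}\right|=0.
\end{equation}
The case $l=1$ is the correlation function $G_2$. The values for all $l$
determine the limiting joint distribution of the two spins.

Two consequences follow. Let ${\cal M}(R)$ be the modulus of the average spin
in an $R\times R$ square. If $\ell_j\le R<\ell_{j+1}$ and $j<j_*$,
(\ref{main}) shows that this average spin differs from the one on a segment of
length $\ell_j$ inside the square by $O(\ve)+o(1)$ in mean square. The latter
is given by (\ref{segment}). For larger $R$, (\ref{main}) gives
$\av{{\cal M}^2}\le\rho_1(j_*\ve)+o(1)$. Taking the limits as before, we see
that the magnetisation of a finite region does not fluctuate in the limit:
\begin{equation}\label{magnetisation}
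\lim_{\beta\to\infty}\ \sup_{R\ge1}\av{|{\cal M}(R)-\rho_1(s)^{1/2}|}=0.
\end{equation}
Next, define the correlation length by
$1/\xi=-\lim_{t\to\infty}t^{-1}\ln G_2(0,t)$. The representation
(\ref{spectral}) implies $G_2(0,t)\le\rme^{-t/\xi}$. Since $\rho_1(s)>0$ for
all $s<1/(n-2)$,
\begin{equation}\label{length}
\liminf_{\beta\to\infty}\frac{\ln\xi}\beta\ge\frac{2\pi}{n-2}.
\end{equation}
This is the constant predicted by Polyakov. The usual infrared bound gives
$2\pi/n$.

Let us finally compare these results with the QLRO picture. For the Heisenberg
model, with $\eta^{XY}=1/(2\pi\beta)$ and $s=\eta^{XY}\ln R$, they read
\begin{equation}
G_2({\bf R})=[1-s]_+^2+o(1),\qquad{\cal M}(R)=[1-s]_+ +o(1),
\end{equation}
the second in probability. At fixed $0<s<1$, the effective exponent
$\eta=-\ln G_2/\ln R$ therefore satisfies
\begin{equation}
\lim_{\beta\to\infty}\frac\eta{2\eta^{XY}}=\frac{-\ln(1-s)}s
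=1+\frac s2+\frac{s^2}3+\cdots.
\end{equation}
For small $s$ this justifies the value $\eta=2\eta^{XY}$ of Ref.~\cite{KBH}. It
does so at distances exponentially large in $\beta$, whereas the original
derivation required $R^2\ll4\beta$. The crossover to $\eta=\eta^{XY}$, which
that derivation gave for $R^2\gg4\beta$ and whose observability was left open,
does not occur on these scales. The exponent increases with $s$ instead, and
the order disappears at $\ln R=2\pi\beta$ to leading order.

Three questions are not settled here. We send $L\to\infty$ first, because
diagonal reflection positivity is unavailable on the finite torus, so a torus
with $L$ comparable to $R$ is not covered. The proof gives no rate of
convergence in $\beta$. Also, (\ref{main}) controls only the absolute error,
and so does not give an upper bound on $\xi$ to match (\ref{length}).

\end{document}
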